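# The multiplicity of complex hypersurfaces is not an outer bi-Lipschitz invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct normal homogeneous hypersurfaces in $\mathbb C^{12}$ that have different degrees and are semialgebraically bi-Lipschitz homeomorphic for the Euclidean distance. The homeomorphism extends to conical neighbourhoods. We also answer the metric version of Zariski's Question B in the negative.

## 1. Introduction

Throughout, "bi-Lipschitz" refers to the Euclidean (outer) distance. A bi-Lipschitz homeomorphism between subsets of $\mathbb C^n$ is *ambient* if it extends to a bi-Lipschitz homeomorphism of $\mathbb C^n$.

The metric form of Zariski's multiplicity problem asks whether bi-Lipschitz homeomorphic complex analytic germs have the same multiplicity. The best previous results are as follows.

- The answer is yes for curves and, by Fernández de Bobadilla, Fernandes and Sampaio, for surfaces [BFS].
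- Birbrair, Fernandes, Sampaio and Verbitsky found counterexamples of dimension three [BFSV]. Fernandes, Jelonek and Sampaio found counterexamples with isolated singularities in every dimension at least three [FJS1]. These are cones over embeddings of $\mathbb P^1\times\mathbb P^m$, of codimension greater than one.
- For hypersurfaces, the setting of Zariski's question, the problem remained open. Jelonek singles out its affine version in [J]. Invariance holds among Brieskorn–Pham hypersurfaces [FJS2]. For ambient maps it holds in multiplicity two [FJS3]. It also holds for ambient maps when the components of the tangent cone have singular loci of dimension at most two, and hence in $\mathbb C^4$ [Sa].

Counterexamples to the topological Zariski conjecture have been announced by OpenAI. As explained in [Sa], they are not ambient bi-Lipschitz equivalent.

Our main result shows that bi-Lipschitz invariance fails for hypersurfaces.

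**Theorem A.** *There are infinitely many pairs of integers $d<d'$ for which there exist irreducible homogeneous polynomials $f,f'$ on $\mathbb C^{12}$, of degrees $d,d'$, with the following properties.*

1. *The hypersurfaces $X=\{f=0\}$ and $X'=\{f'=0\}$ are normal.*
2. *There is a semialgebraic, norm-preserving, bi-Lipschitz homeomorphism $X\to X'$.*
3. *For some $\eta>0$, it extends to a bi-Lipschitz homeomorphism*
$$\{|f(x)|\le\eta|x|^d\}\longrightarrow\{|f'(x)|\le\eta|x|^{d'}\}.$$

Taking products with affine spaces, we see that for every $n\ge12$, neither the multiplicity nor the degree of a normal hypersurface in $\mathbb C^n$ is a bi-Lipschitz invariant.

The homeomorphism does not extend to all of $\mathbb C^{12}$ (Remark 5.1). So we do not settle the ambient conjecture, called Metric Question A in [FJS1]. Part 3 shows that a proof of it must use more than the ambient Lipschitz geometry of a conical neighbourhood.

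In [FJS1], the ambient conjecture is reduced to *Metric Question B*: do ambient bi-Lipschitz equivalent hypersurfaces have homeomorphic projectivized tangent cones? The answer is no.

**Theorem B.** *There are two homogeneous hypersurfaces in $\mathbb C^6$ that are related by a real linear isometry but whose projectivizations are not homeomorphic.*

For Theorem A we use Pfaffian hypersurfaces that are singular along a smooth projective surface. Sections 3–5 show that, in odd degree, two Euler characteristics determine the bi-Lipschitz type of the cone. Section 6 makes both agree for two different degrees. Combining a topological classification with coincidences of power sums is an idea used by Libgober and Wood for complete intersections [LW].

## 2. The hypersurfaces

### 2.1. The transversal singularity

Put $r=15\cdot8128+1$ and $e=15r$. Both are odd. The polynomial
$$F(z)=z_1z_2+z_3z_4+z_5z_6+z_7^3+z_8^5+z_9^r$$
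has an isolated singularity with Milnor number $\mu=8(r-1)$.

**Lemma 2.1.** *There is an orientation-preserving homeomorphism $j:(\mathbb R^{16},0)\to(F^{-1}(0),0)$ that is a diffeomorphism away from $0$.*

*Proof.* Consider the Brieskorn exponents $(2,2,2,2,2,2,3,5,15\kappa+1)$. By [Br], the link is a homotopy $15$-sphere. Up to a fixed sign, the signature of the Milnor fibre is
$$\sigma_\kappa=\sum_{i=1}^{2}\sum_{l=1}^{4}\sum_{m=1}^{15\kappa}\operatorname{sign}\sin\pi\Big(\frac i3+\frac l5+\frac m{15\kappa+1}\Big).$$
Each interval $(n/15,(n+1)/15)$, $0\le n<15$, contains exactly $\kappa$ of the numbers $m/(15\kappa+1)$. Hence $\sigma_\kappa=\kappa\sigma_1$. Also $8\mid\sigma_1$, because the intersection form is even and unimodular.

The class of the link in $bP_{16}\cong\mathbb Z/8128$ is $\pm\sigma_\kappa/8$ [KM]. For $\kappa=8128$ the link is therefore the standard sphere. Extend a diffeomorphism from $S^{15}$ to the link by the weighted action of $\mathbb R_{>0}$. ∎

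### 2.2. The family

Call a sequence of positive integers $a=(a_1,\dots,a_k)$ *admissible* if $k\ge6$ is even and $d=\sum a_i=et$ with $t$ odd. Set $(d_1,d_2,d_3)=(d/3,d/5,d/r)$.

Let $\varphi$ be a skew $k\times k$ matrix of forms on $\mathbb C^{12}$ with $\deg\varphi_{il}=a_i+a_l$. Let $u_i$ be a form of degree $d_i$. Define
$$f=\operatorname{Pf}\varphi+u_1^3+u_2^5+u_3^r .$$
This is homogeneous of degree $d$. Write
$$\Phi=(\varphi,u_1,u_2,u_3):\mathbb C^{12}\to\mathbb A=\mathrm{Skew}_k\times\mathbb C^3 .$$
Let $R=\{(M,0):\operatorname{rank}M=k-4\}$, a smooth subvariety of $\mathbb A$ of codimension $9$.

**Lemma 2.2.** *For every admissible $a$ one can choose $\Phi$ so that:*

1. *on $\mathbb C^{12}\setminus0$, the matrix $\varphi$ has corank at most $4$, and $\Phi$ is transverse to $R$ and to the smooth part of $\{\operatorname{Pf}M+u_1^3+u_2^5+u_3^r=0\}\subset\mathbb A$;*
2. *$\Phi^{-1}(R)$ is nonempty, connected and simply connected.*

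*Proof.* Evaluation at any $x\ne0$ maps the space of all $\Phi$ onto $\mathbb A$. Matrices of corank at least $6$ have codimension $15$. By Bertini's theorem, (1) holds on a nonempty Zariski open set.

The group $SL_k$ acts transitively on $R$. The stabilizer is an extension of $Sp_{k-4}\times SL_4$ by a unipotent group, so it is connected. Hence $R$ is simply connected, and so is $T_0=(\mathbb C^{12}\setminus0)\times R$.

Give the coordinates $y_1,\dots,y_s$ of $\mathbb A$ the weights prescribed by the degrees of $\Phi$, ordered so that $m_1\ge\dots\ge m_s$. The coordinates $x_i$ of $\mathbb C^{12}$ have weight $1$. Then $\mathbb C^*$ acts freely on $T_0$, with quotient of dimension $s+2$.

Successively put $T_l=T_{l-1}\cap\{G_l=0\}$, where $G_l$ is a general weighted form of degree $m_l$ in $x,y_l,\dots,y_s$. This equation expresses $y_l$ as a polynomial in $x,y_{l+1},\dots,y_s$.

The forms available at step $l$ include $x_i^{m_l-1}x_n$, and $x_i^{m_l-m_n}y_n$ for $n\ge l$. They therefore embed $T_{l-1}/\mathbb C^*$ in a projective space. The quasi-projective Lefschetz theorem [GM, II.1.2] says that a smooth $n$-dimensional variety and its general hyperplane section form an $(n-1)$-connected pair. Thus each pair $(T_{l-1},T_l)$ is $2$-connected, and $T_s$ is connected and simply connected.

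Solving the equations gives $y=\Phi(x)$, with $T_s\cong\Phi^{-1}(R)$. Every $\Phi$ arises from some sequence of equations $G_l$. So the general choices can be made with $\Phi$ in the open set where (1) holds. ∎

Fix such a $\Phi$ for each $a$. Let $X=\{f=0\}$, let $V\subset\mathbb P^{11}$ be its projectivization, and let $h$ be the hyperplane class.

The critical points of $f$ on $X\setminus0$ are exactly the points of $\Phi^{-1}(R)$. Hence $Z=\operatorname{Sing}V$ is a smooth surface. By Serre's criterion $X$ is normal, so $f$ is irreducible and the multiplicity of $X$ at $0$ is $d$.

Regard $\varphi$ as a skew form on $E=\bigoplus\mathcal O(-a_i)$. On $Z$ it has a kernel bundle $A$ of rank $4$. Since $E/A$ is symplectic, $\det A^*=\mathcal O(d)$. Transversality identifies the normal bundle of $Z$ in $\mathbb P^{11}$ as
$$N=\Lambda^2A^*\oplus\mathcal O(d_1)\oplus\mathcal O(d_2)\oplus\mathcal O(d_3).\tag{1}$$

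Primes denote the objects attached to a second admissible sequence $a'$. Theorem A follows from the next two results.

**Theorem 2.3.** *If $\chi(Z)=\chi(Z')$ and $\chi(V)=\chi(V')$, then $f,f'$ satisfy parts 2 and 3 of Theorem A.*

**Theorem 2.4.** *For infinitely many pairs $d<d'$ there are admissible sequences with these sums such that $\chi(Z)=\chi(Z')$ and $\chi(V)=\chi(V')$.*

## 3. The singular locus of the link

Let $S\subset\mathbb C^{12}$ be the unit sphere. Put $K=X\cap S$ and $\Sigma=\Phi^{-1}(R)\cap S$. These are circle bundles over $V$ and $Z$.

The $5$-manifold $\Sigma$ is simply connected by Lemma 2.2, and hence so is $Z$. By the Gysin sequence, $H_2(\Sigma)$ is free of rank $b=\chi(Z)-3$.

Each $\mathcal O(m)$ has a tautological trivialization over $S$. So the pullback of $A$ to $\Sigma$ has structure group $SU(4)$. It is trivial, since $H^4(\Sigma)=0$ and $\pi_4SU(4)=0$. A frame of $A$ over $\Sigma$ trivializes (1). It thus gives a stable framing
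$$\tau:\ T\Sigma\oplus\mathbb R\oplus\mathbb C^9\cong\mathbb C^{12}.$$

Below, *Nash* means smooth and semialgebraic.

**Lemma 3.1.** *For each homotopy class of frames of $A$ there are a ball $B\subset\mathbb C^9$ about $0$ and a Nash tubular neighbourhood $\Theta:\Sigma\times B\to S$, inducing the corresponding normal framing, such that $f(\Theta(\sigma,z))=F(z)$.*

*Proof.* By approximation, take the frame $v_1,\dots,v_4$ of $\ker\varphi|_\Sigma$ to be Nash. Let $\rho$ be the nearest-point retraction onto $\Sigma$. For $x\in S$ near $\Sigma$, let $C_x$ be the Hermitian complement of $\ker\varphi(\rho x)$. The form $\varphi(x)$ is nondegenerate on $C_x$.

Let $v_i(x)$ be the unique vector in $v_i(\rho x)+C_x$ that is $\varphi(x)$-orthogonal to $C_x$. Then
$$\operatorname{Pf}\varphi(x)=\lambda(x)\operatorname{Pf}\big(\varphi(x)(v_i(x),v_l(x))\big)_{1\le i,l\le4}$$
for a nowhere zero Nash function $\lambda$. Replace $v_1$ by $\lambda v_1$. This preserves the homotopy class of the frame, since $\Sigma$ is simply connected.

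Let $z_1,\dots,z_6$ be the entries above the diagonal of the resulting $4\times4$ matrix, suitably ordered and signed. Let $z_{6+i}=u_i$. Then $f=F(z)$. By transversality, $(\rho,z)$ is a diffeomorphism near $\Sigma$. Take $\Theta$ to be its inverse. ∎

Since $\Sigma$ is stably framed, it is spin. By Smale's classification of simply connected spin $5$-manifolds [Sm],
$$\Sigma\cong\partial\Omega,\qquad \Omega=\natural_b(S^2\times D^4).$$
The oriented manifold $\Omega\simeq\bigvee S^2$ has a unique stable framing up to homotopy. Call its restriction to the boundary $\tau_0$. Choose the identification so that $\tau$ and $\tau_0$ give the same orientation.

**Proposition 3.2.** *The frame of $A$ can be chosen so that $\tau\simeq\tau_0$.*

*Proof.* The two framings differ by a class $g\in[\Sigma,SO]=H^3(\Sigma;\mathbb Z)$. Every class in $H^3(\Sigma;\mathbb Z)$ is represented by a map $\gamma:\Sigma\to SU(4)$.

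As a real representation of $SU(4)=\mathrm{Spin}(6)$, the space $\Lambda^2\mathbb C^4$ is two copies of $\mathbb R^6$. So changing the frame by $\gamma$ changes $g$ by $\pm2[\gamma]$. It suffices to show that $g$ is even.

A bundle trivialized over a subspace descends to the quotient space, and so has relative Stiefel–Whitney classes. Let $W\to Z$ be the disc bundle of $\mathcal O(-1)$, so that $\partial W=\Sigma$. We claim that
$$(w_4+w_2^2)(TW,\tau)=0\quad\text{in }H^4(W,\Sigma;\mathbb Z/2).\tag{2}$$

Let $\widehat W\to\mathbb P^{11}$ be the corresponding disc bundle, with boundary $S$. In degrees $2$ and $4$, its relative and absolute cohomology agree. Let $U\in H^2(\widehat W,S;\mathbb Z/2)$ correspond to $h$. Trivialize $T\widehat W|_S=T\mathbb C^{12}|_S$ in the standard way. The relative total classes of $T\widehat W$ and $\mathcal O(m)$ are then $(1+U)^{13}$ and $1+mU$, in degrees at most $4$.

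Let $Z_0\simeq\bigvee S^2$ be $Z$ minus an open ball, with preimages $W_0$ and $\Sigma_0$. By the Thom isomorphism, it is enough to prove (2) on $(W_0,\Sigma_0)$. Topologically, $A^*|_{Z_0}\cong\mathcal O(d)\oplus\mathcal O^{\oplus3}$. Therefore
$$N|_{Z_0}\cong\mathcal O(d)^{\oplus3}\oplus\mathcal O^{\oplus3}\oplus\bigoplus_{i=1}^3\mathcal O(d_i).$$

This splitting gives a frame of $A$ over the simply connected space $\Sigma_0$. Up to homotopy, it differs from our frame by a map to $SU(4)$. The two resulting bundles over $W_0/\Sigma_0$ obtained from $N$ thus differ stably by $2\xi$, where $\xi$ is pulled back from the suspension of $\Sigma_0$. Products vanish on a suspension, so $w(2\xi)=w(\xi)^2=1$.

Since $d,d_1,d_2,d_3$ are odd, the relative total class of $N$ is $(1+U)^6$. Hence
$$w(TW_0,\tau)=(1+U)^7=1+U+U^2+\cdots,$$
which proves (2).

On the closed orientable $6$-manifold $Y=W\cup_\Sigma\Omega$, the Wu class $v_4=w_4+w_2^2$ vanishes for dimension reasons. It is the sum of the images of the relative classes of the two pieces. The map
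$$H^4(\Omega,\Sigma;\mathbb Z/2)=H^4(Y,W;\mathbb Z/2)\to H^4(Y;\mathbb Z/2)$$
is injective, because $H^3(W;\mathbb Z/2)=0$. So (2) gives $(w_4+w_2^2)(T\Omega,\tau)=0$.

Since $\tau_0$ extends over $\Omega$, the bundle $(T\Omega,\tau)$ is pulled back from the bundle with clutching map $g$ on the suspension of $\Sigma$. Its $w_2$ vanishes. Its $w_4$ is the coboundary of $g\bmod2$, because the generating stable bundle on $S^4$ has $w_4\ne0$. This coboundary map is injective, since $H^3(\Omega;\mathbb Z/2)=0$. Thus $g$ is even. ∎

From now on, choose $\Theta$ using this frame.

## 4. The link as a manifold

Put $K^\circ=K\setminus\Sigma$. The function $f|_S$ is a submersion along $K^\circ$, so $df$ gives $K^\circ$ a stable framing.

For a small closed disc $D\subset\mathbb R^{16}$ about $0$, define
$$\iota:\Sigma\times D\to K,\qquad\iota(\sigma,v)=\Theta(\sigma,j(v)).$$
Declaring $\iota$ a smooth embedding extends the smooth structure of $K^\circ$ over $\Sigma$. Denote the resulting closed oriented $21$-manifold by $\widehat K$.

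By [Mi, Theorem 5.2], $K$ is $9$-connected. Since $\Sigma$ has codimension $16$, the same is true of $K^\circ$. Moreover, every sphere of dimension at most $11$ in $\widehat K$ can be pushed into $K^\circ$, so $T\widehat K$ is stably trivial on it.

**Lemma 4.1.** *The group $H_{10}(K)$ is free of rank $\beta=\chi(V)-11$. Every element of $d\cdot H^{11}(S^1\wedge K)$ is the pullback of the generator under a map $S^1\wedge K\to S^{11}$.*

*Proof.* Near $Z$, the variety $V$ is locally $\mathbb C^2\times F^{-1}(0)$. It is therefore an oriented topological $20$-manifold. By the Lefschetz theorem, $H_i(V)=H_i(\mathbb P^{11})$ for $i<10$. By duality, $H_{11}(V)=0$ and $H_{10}(V)$ is free of rank $\chi(V)-10$.

The Gysin sequence identifies $H_{10}(K)$ with
$$L=\{y\in H_{10}(V):\langle h^5,y\rangle=0\}.$$
This proves the first assertion. The sequence also shows that the transfer $H_{10}(V)\to H_{11}(K)$ is onto and kills $y_0=h^5\cap[V]$.

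For every $y$, the class $dy-\langle h^5,y\rangle y_0$ lies in $L$. Hence each element of $dH_{11}(K)$ is the transfer of an element of $L$.

By the Hurewicz theorem, an element of $L$ is represented by a $10$-sphere in $V\setminus Z$ that lifts to $K^\circ$. Since $V\setminus Z$ is a simply connected $20$-manifold, Whitney's theorem lets us take the sphere embedded. Its normal bundle $\nu$ has rank $10$ and is stably trivial, so $\nu\oplus\mathbb R$ is trivial.

The preimage of this sphere in $K^\circ$ represents the transfer, and has trivial normal bundle in $\widehat K\times\mathbb R$. Its Pontryagin–Thom collapse realizes the suspension of its Poincaré dual. ∎

**Proposition 4.2.** *After removal of an open disc from each, $\widehat K$ and $\#_\beta(S^{10}\times S^{11})$ are diffeomorphic.*

*Proof.* We first split $\widehat K$ by the standard plumbing argument; compare [W]. If $\beta>0$, choose classes in $H_{10}$ and $H_{11}$ with intersection number $1$. Both are spherical by the Hurewicz theorem.

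Haefliger's theorem [H] says that a $(2m-n+1)$-connected map from a closed $m$-manifold to an $n$-manifold is homotopic to an embedding if $2n\ge3(m+1)$. So both classes are represented by embedded spheres. By the Whitney trick, these can be made to meet transversely in one point.

The $10$-sphere has a stably trivial normal bundle of rank $11$, which is therefore trivial. Let $\nu$ be the normal bundle of the $11$-sphere. A neighbourhood of the two spheres is diffeomorphic to the sphere bundle $S(\nu\oplus\mathbb R)$ minus a disc. Splitting it off and repeating gives
$$\widehat K\cong S(\xi_1)\#\cdots\#S(\xi_\beta)\#(\text{a homotopy sphere}).$$
Here each $\xi_i=\nu_i\oplus\mathbb R$ is a stably trivial bundle of rank $11$ on $S^{11}$. It is thus either trivial or $TS^{11}$. We must exclude the second case.

The punctured manifold is homotopy equivalent to a wedge of $10$-spheres $x_i$ and $11$-spheres $y_i$. By [JW], the top cell is attached, up to signs, by
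$$\sum_i\big([x_i,y_i]+x_i\circ J(\nu_i)\big),$$
where $J$ is the $J$-homomorphism. Suspension kills the Whitehead products and takes $J(\nu_i)$ to $\pm J(\xi_i)\in\pi_{21}(S^{11})$.

Fix $i$. Lemma 4.1 gives a map $S^1\wedge K\to S^{11}$ of degree $d$ on the suspension of $x_i$, and of degree $0$ on the suspensions of the other $x_l$. Its composite with the suspended attaching map is null. Since each $J(\xi_l)$ is a suspension, this gives $dJ(\xi_i)=0$.

But $J(TS^{11})$ is the Whitehead square of the identity of $S^{11}$, up to sign. It has order exactly $2$, since $11\ne1,3,7$ [Ad]. As $d$ is odd, $\xi_i$ is trivial.

Finally, a homotopy $21$-sphere minus an open disc is a disc. ∎

## 5. Proof of Theorem 2.3

Since $\chi(Z)=\chi(Z')$, Proposition 3.2 gives a diffeomorphism $\psi:\Sigma\to\Sigma'$ with $\psi^*\tau'\simeq\tau$. By approximation we may take $\psi$ to be Nash.

Choose small round balls $\Delta\subset K^\circ$ and $\Delta'\subset K'^\circ$ in Nash charts, away from the images of $\iota$ and $\iota'$. Since $\chi(V)=\chi(V')$, Proposition 4.2 gives a diffeomorphism
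$$\Psi:\widehat K\setminus\operatorname{int}\Delta\to\widehat K'\setminus\operatorname{int}\Delta'.$$
We may take it to preserve orientation, because the standard connected sum has an orientation-reversing diffeomorphism.

**Matching the singular loci.** Shrink $D$ into a small disc away from its centre. This isotopes $\iota$ into $K^\circ$. Its normal framing, together with the stable framing of $K^\circ$, induces $\tau$ on $\Sigma$. Indeed, in the chart $\Theta$ the function $f$ depends only on $z$, so the two constructions differ by a constant orientation-preserving matrix.

The manifold $K^\circ\setminus\Delta$ is $9$-connected, and $21\ge2\cdot5+2$. By general position we can isotope the embedding further into an oriented coordinate ball. On that ball the stable framing of $K^\circ$ is homotopic to the standard one. We have thus isotoped $\iota$ to a framed embedding of $\Sigma$ in $\mathbb R^{21}$ that induces $\tau$. The same holds for $\iota'\circ(\psi\times\mathrm{id})$.

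Two such framed embeddings are isotopic. Their cores are isotopic by general position, and their framings then agree because $[\Sigma,O(16)]=[\Sigma,O]$. Oriented coordinate balls are also unique up to isotopy. By isotopy extension we may therefore assume that
$$\Psi\circ\iota=\iota'\circ(\psi\times\mathrm{id}).$$
The same map $j$ was used on both sides. So near $\Sigma$, the map $\Psi$ is the restriction of the Nash diffeomorphism
$$\Theta'\circ(\psi\times\mathrm{id})\circ\Theta^{-1}\tag{3}$$
between open subsets of $S$. In particular, it is bi-Lipschitz there for the Euclidean distance.

**Filling the disc.** After an isotopy near $\partial\Delta$, the boundary map is Nash and $\Psi$ is radial on a collar. Extend $\Psi$ radially over $\Delta$. The radial extension of a bi-Lipschitz map between subsets of unit spheres is bi-Lipschitz, as follows from
$$|sx-s'y|^2=(s-s')^2+ss'|x-y|^2\qquad(|x|=|y|=1).\tag{4}$$
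Let $p$ be the centre of $\Delta$. We now have a homeomorphism $\Psi:K\to K'$ that is semialgebraic and bi-Lipschitz near $\Sigma\cup\{p\}$, and a diffeomorphism elsewhere.

**Making the map semialgebraic.** Choose a semialgebraic $C^1$ cutoff $\lambda$, equal to $1$ near $\Sigma\cup\{p\}$ and supported where $\Psi$ is semialgebraic. Choose a polynomial map $\Psi_1$ that is $C^1$-close to $\Psi$ on the compact closure of $\{\lambda<1\}$. On that set, replace $\Psi$ by the nearest-point projection of $\lambda\Psi+(1-\lambda)\Psi_1$ to $K'^\circ$.

For a close enough approximation, the new map is a $C^1$ diffeomorphism off $\Sigma\cup\{p\}$, and it is unchanged near that set. It is semialgebraic and locally bi-Lipschitz. By compactness it is bi-Lipschitz. By (4), its radial extension $X\to X'$ proves part 2 of Theorem A.

**Extending to a neighbourhood.** Choose a connection for the submersion $F$ on $B\setminus0$. Choose connections for $f|_S$ and $f'|_S$ near $K^\circ$ and $K'^\circ$ that agree, close to $\Sigma$ and $\Sigma'$, with the corresponding product connections.

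Lifting rays from $0\in\mathbb C$ identifies a neighbourhood of $K^\circ$ in $S$ with a neighbourhood of $K^\circ\times0$ in $K^\circ\times\mathbb C$. The same holds for $K'^\circ$. In these coordinates, $\Psi\times\mathrm{id}$ agrees with (3) near the points of $K^\circ$ that are close to $\Sigma$.

The two maps patch to a locally bi-Lipschitz local homeomorphism $\widetilde\Psi$, defined near $K$, with $f'\circ\widetilde\Psi=f$. It is injective on the compact set $K$, and hence on a neighbourhood. For small $\eta$ it maps $S\cap\{|f|\le\eta\}$ bi-Lipschitzly onto $S\cap\{|f'|\le\eta\}$. Radial extension proves part 3. ∎

**Remark 5.1.** Irreducible homogeneous hypersurfaces in $\mathbb C^{12}$ that are ambiently homeomorphic and have different degrees must satisfy $\chi(V)=12$ [Sa, §2]. Our $V$ has rational singularities, so $b_{10}(V)\ge h^{10}(\mathcal O_V)=\binom{d-1}{11}$. Hence $\chi(V)=10+b_{10}(V)>12$, and our pairs are not ambiently homeomorphic.

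## 6. Proof of Theorem 2.4

### 6.1. The two Euler characteristics

Write $p_i=\sum_l a_l^i$. Pragacz's formula [Pr] says that the pushforward of the Schur class $s_\lambda(A^*)$ from the corank-four locus of a skew form on $E$ is the Schur $P$-class $P_{\lambda+(3,2,1,0)}(E^*)$. Since $d_1d_2d_3=e^2t^3$, we get
$$\int_Zh^2=e^2t^3\delta,\qquad\int_Zc_2(A^*)=e^2t^3\varepsilon,$$
where
$$\delta=P_{321}(a)=\frac{p_1^6-5p_1^3p_3-5p_3^2+9p_1p_5}{45},\tag{5}$$
$$\varepsilon=P_{431}(a)=-\frac{p_1p_7}{7}+\varepsilon_0(p_1,p_3,p_5).\tag{6}$$
Here $\varepsilon_0$ is a rational polynomial, independent of $k$, and homogeneous of weight $8$ when $p_i$ has weight $i$.

The expansions (5) and (6) follow from the standard identities [Ma, III.8]
$$\sum q_nz^n=\exp\Big(2\sum_{i\text{ odd}}\frac{p_iz^i}{i}\Big),\qquad q_{m,n}=q_mq_n+2\sum_{i=1}^n(-1)^iq_{m+i}q_{n-i},$$
$$8P_{lmn}=q_{l,m}q_n-q_{l,n}q_m+q_{m,n}q_l.$$

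We have $c_1(\Lambda^2A^*)=3dh$ and $c_2(\Lambda^2A^*)=3d^2h^2+2c_2(A^*)$. By (1),
$$c_2(Z)=\alpha(t)h^2-2c_2(A^*)$$
for a fixed $\alpha\in\mathbb Z[t]$ of degree at most $2$. Substituting $p_1=et$ gives
$$\chi(Z)=e^2\,\Gamma(t,p_3,p_5,p_7),\qquad\Gamma=t^3\big(\alpha(t)\delta-2\varepsilon\big).\tag{7}$$
If $t$ has weight $1$, then $\Gamma$ has weight at most $11$. It is affine in $p_7$, with slope $2et^4/7$.

Let $C$ be the intersection of $Z$ with a general hypersurface of degree $d$. Put $c=68r+15$, so that $4d+d_1+d_2+d_3=ct$. Adjunction gives
$$-\chi(C)=d(ct-12)\int_Zh^2 .$$
The Parusiński–Pragacz formula [PP] reads $\chi(V)=\chi_0(t)-\mu\,\chi(Z\setminus C)$. Here
$$\chi_0(t)=12+\frac{(1-et)^{12}-1}{et}\in\mathbb Z[t]$$
is the Euler characteristic of a smooth hypersurface of degree $d$. Therefore
$$\chi(V)+\mu\chi(Z)=\chi_0(t)-\mu e^3M(t)\,\delta,\qquad M(t)=t^4(ct-12).\tag{8}$$

We will match (8) using $p_3$ and $p_5$, and then match (7) using $p_7$.

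### 6.2. Varying the power sums independently

**Lemma 6.1.** *There are a positive integer $Q$ and a constant $c_0>0$ with the following property. For every large $d$ there are integers $0\le b_i\le d^i$, $i=3,5,7$, such that for all integers $|n_i|\le c_0d^i$, some sequence of positive integers of even length at least $6$ has*
$$p_1=d,\qquad p_i=b_i+Qn_i\quad(i=3,5,7).$$

*Proof.* The five vectors $(1,m,m^3,m^5,m^7)$, $m=1,\dots,5$, are linearly independent, by Descartes' rule of signs. Their integer span contains $Q\mathbb Z^5$ for some $Q>0$. So for each $i=3,5,7$ there are multisets $A_i,B_i$ of positive integers, of equal size, whose $i$-th power sums differ by $Q$ and whose other power sums among $p_1,p_3,p_5,p_7$ agree.

For each $i$ and each $0\le l<L$, take $2^i$ copies of both $2^lA_i$ and $2^lB_i$. The total sum is at most $C_02^L$, with $C_0$ constant. Choose $L$ maximal with $C_02^L\le d-2$. Append one or two positive integers to make the sum $d$ and the length even. Let $b_i$ be the resulting power sums.

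Exchanging a copy of $2^lA_i$ for $2^lB_i$, or the reverse, changes $p_i$ by $\pm Q2^{il}$. It preserves the length and the other three sums. Expansion in base $2^i$ realizes every $|n_i|<2^{iL}$. Finally, $2^L>(d-2)/(2C_0)$. ∎

### 6.3. Choosing the degrees

Choose a positive integer $N_0$ such that $N_0\Gamma$ has integer coefficients. Put
$$G=2eQN_0,\qquad G_1=45\mu e^4G.$$
Since $\gcd(c,6)=1$, there is a residue class modulo $G_1$ on which $t(ct-12)$ is coprime to $G_1$. Indeed, at the primes $2$ and $3$ any unit works, and at any other prime at most two residues are excluded.

Let $t<t'$ be consecutive primes in this class, and let $t\to\infty$. The prime number theorem in progressions gives $t'-t=o(t)$.

Apply Lemma 6.1 to $d=et$. For $d'=et'$, append $d'-d$ ones to the sequences from that lemma. This number is even. The base values become $b_i'=b_i+e(t'-t)$.

Consequently, admissible sequences realize
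$$p_3=b_3+9eGn,\qquad p_5=b_5+5Gm,\qquad p_7=b_7+Ql\tag{9}$$
for any integers $n=o(t^3)$, $m=o(t^5)$, $l=o(t^7)$. The same holds, independently, with primes on all the variables.

Let $\delta_0=\delta(d,b_3,b_5)$. Formula (5) gives
$$\delta=\delta_0+eGx,\qquad x=tm-n(d^3+2b_3+9eGn).\tag{10}$$
Any integer $x=o(t^6)$ is attainable provided that
$$b_3^2-9eGx\ \text{ is a square modulo }t.\tag{11}$$
To see this, choose $0\le n<t$ with $(9eGn+b_3)^2\equiv b_3^2-9eGx\pmod t$. Then (10) determines an integer $m=o(t^5)$. The same statements hold for $\delta'_0$, $x'$ and $t'$.

### 6.4. Matching (8)

Write $M=M(t)$ and $M'=M(t')$. We must solve
$$\mu e^4G\,(M'x'-Mx)=\Lambda,\tag{12}$$
where
$$\Lambda=\big(\chi_0(t')-\mu e^3M'\delta'_0\big)-\big(\chi_0(t)-\mu e^3M\delta_0\big).$$

The number $45\Lambda$ is the difference of the values of a fixed integer polynomial, of weight at most $11$, at $(t',b_3',b_5')$ and $(t,b_3,b_5)$. Hence $t'-t$ divides $45\Lambda$, and $\Lambda=o(t^{11})$.

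The integers $c(t'-t)\pm12$ are nonzero and $o(t)$. So for large $t$ we have $t\nmid M'$ and $t'\nmid M$. It follows that
$$g:=\gcd(M,M')=\gcd(ct-12,ct'-12).$$
This number is coprime to $c$, so it divides $t'-t$. It is also coprime to $G_1$. Thus $gG_1\mid t'-t$, and $\Lambda/(\mu e^4G)$ is an integer multiple of $g$.

Therefore (12) has an integer solution $(x_0,x_0')$ with $0\le x_0<M'$, and then $x'_0=o(t^6)$. All the pairs
$$(x,x')=(x_0+M'y,\ x_0'+My),\qquad1\le y\le H:=\lfloor t^{9/10}\rfloor,$$
are solutions of size $o(t^6)$. We need one that satisfies (11) on both sides.

The expression in (11) is a linear function $\ell(y)$ whose slope is invertible modulo $t$. Its counterpart $\ell'(y)$ has slope invertible modulo $t'$. Using Legendre symbols, consider
$$\sum_{y=1}^H\left(1+\Big(\frac{\ell(y)}t\Big)\right)\left(1+\Big(\frac{\ell'(y)}{t'}\Big)\right).\tag{13}$$
By the Chinese remainder theorem, the product of the two symbols is a fixed sign times a translate of the Jacobi symbol modulo $tt'$.

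Burgess's theorem [Bu] bounds the sum of a nonprincipal character modulo $q$ over any $H$ consecutive integers by $O_\epsilon(H^{1/2}q^{3/16+\epsilon})$. For $q=t,t',tt'$ this is $O(t^{0.83})=o(H)$. Thus (13) equals $H+o(H)$.

Some summand is therefore positive. For that $y$, condition (11) holds on both sides. We have now chosen $p_3,p_5,p_3',p_5'$ so that the two values of (8) agree.

### 6.5. Matching (7)

It remains to solve
$$\frac{2eQ}7\,(t^4l-t'^4l')=\Gamma(t',p_3',p_5',b_7')-\Gamma(t,p_3,p_5,b_7).$$
The two arguments of $\Gamma$ are congruent modulo $G$. Hence the right side lies in $(G/N_0)\mathbb Z=2eQ\mathbb Z$. Their coordinates of weight $i$ are $O(t^i)$ and differ by $o(t^i)$, so the right side is $o(t^{11})$.

Since $t$ and $t'$ are coprime, there is an integer solution with $0\le l'<t^4$, and then $l=o(t^7)$. These values are allowed in (9), and they do not affect (8).

Both Euler characteristics now agree. This works for every sufficiently large prime $t$ in the chosen class. Theorem 2.4 follows, and with it Theorem A. ∎

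## 7. Proof of Theorem B

We adapt Rybnikov's idea of combining an arrangement with its complex conjugate.

The MacLane arrangement consists of eight lines $L_1,\dots,L_8\subset\mathbb P^2$. It has eight triple points, three on each line. Rybnikov proved that no isomorphism between the fundamental groups of the complements of $\bigcup L_i$ and $\bigcup\overline L_i$ takes the homology class of the meridian of $L_i$ to that of $\overline L_i$ for every $i$ ([R]; see also [ACCM, Theorem 3.8]).

Add $i$ general lines through the $i$-th triple point, for $i=1,\dots,8$. Let $q$ be the product of the resulting $44$ linear forms.

*Claim. Every homeomorphism of $\mathbb P^2$ that preserves $\{q=0\}$ acts as $+1$ on $H^2(\mathbb P^2)$.*

The eight marked points have multiplicities $4,\dots,11$, and all other singular points are double points. So such a homeomorphism fixes the marked points, and hence preserves each $L_i$. Suppose it acts as $-1$. Its composite with complex conjugation takes $L_i$ to $\overline L_i$ and acts as $+1$. The composite preserves the orientations of the plane and of the lines, and therefore the meridian classes. This contradicts Rybnikov's theorem and proves the claim.

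Let $\bar q$ be $q$ with conjugated coefficients. The isometry $(x,y)\mapsto(x,\bar y)$ of $\mathbb C^3\times\mathbb C^3$ maps
$$\{q(x)q(y)=0\}\quad\text{onto}\quad\{q(x)\bar q(y)=0\}.$$
Suppose that $\theta$ is a homeomorphism between their projectivizations in $\mathbb P^5$. It maps hyperplanes to hyperplanes, because these are the closures of the connected components of the set of manifold points.

The planes $\Pi_1=\{y=0\}$ and $\Pi_2=\{x=0\}$ each lie on $44$ of the hyperplanes. Any other plane lies on at most $12$. After interchanging $x$ and $y$ in the source if necessary, $\theta$ therefore preserves each $\Pi_i$.

By the Lefschetz theorem, $H^2$ of either projective hypersurface is $\mathbb Zh$. So $\theta$ acts by the same sign on $H^2(\Pi_1)$ and $H^2(\Pi_2)$.

On $\Pi_1$, the map $\theta$ preserves $\{q=0\}$, so the sign is $+1$ by the claim. On $\Pi_2$, it maps $\{q=0\}$ to $\{\bar q=0\}$. Applying the claim to its composite with conjugation shows that the sign is $-1$. This is a contradiction. ∎
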